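\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\res}{\restriction}
\newcommand{\symd}{\triangle}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\Borel}{\mathcal{B}}
\newcommand{\Null}{\mathfrak{N}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pv}{\bar{p}}
\newcommand{\qv}{\bar{q}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sH}{\mathrm{H}}
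\newcommand{\given}{\mathbin{|}}
\newcommand{\salg}{\sigma\text{-}\mathrm{alg}}
\newcommand{\rh}{h^{\mathrm{Rok}}}

\begin{document}

\title[Krieger's theorem for Borel actions]{Krieger's finite generator theorem for Borel actions of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finite generator theorem for Borel actions of arbitrary countable groups in which no null set is discarded. If every ergodic measure of an aperiodic action is assigned a probability vector whose Shannon entropy exceeds its Rokhlin entropy, then a single partition has all of these distributions and generates the Borel $\sigma$-algebra exactly. This strengthens the non-ergodic generator theorem of Alpeev and Seward and extends Hochman's Borel generator theorem from $\Z$ to all countable groups. We also treat the case of equality, and we characterize the Borel actions which embed into the full shift on $k$ symbols.
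\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

Let $G$ be a countable group and let $G \acts X$ be a Borel action on a standard Borel space. The action is \emph{aperiodic} if all of its orbits are infinite. We denote by $\M_G(X)$ the space of invariant Borel probability measures and by $\E_G(X)$ the subspace of ergodic ones. For $\xi \subseteq \Borel(X)$, let $\salg_G(\xi)$ be the $\sigma$-algebra generated by the translates of the sets in $\xi$. A countable Borel partition $\alpha$ is a \emph{Borel generator} if $\salg_G(\alpha) = \Borel(X)$, where the equality is literal. Having a Borel generator with $k$ pieces is the same as having an equivariant Borel embedding into the shift $k^G$.

Write $\Null_\mu$ for the ideal of $\mu$-null Borel sets. For $\nu \in \E_G(X)$ and a $G$-invariant sub-$\sigma$-algebra $\cF$, the \emph{relative Rokhlin entropy} \cite{S19a} is
$$\rh_G(X, \nu \given \cF) = \inf \Big\{ \sH_\nu(\alpha \given \cF) : \salg_G(\alpha) \vee \cF = \Borel(X) \bmod \Null_\nu \Big\},$$
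with $\alpha$ ranging over countable Borel partitions. We omit $\cF$ when it is trivial. The Rokhlin entropy of a non-ergodic measure is the average of the entropies of its ergodic components \cite[Cor.~1.3]{AS}. For $\alpha = \{A_i : i \in \N\}$ we set $\dist_\nu(\alpha) = (\nu(A_i))_{i \in \N}$. Our starting point is the main theorem of Alpeev and Seward, whose ergodic case is Seward's extension of Krieger's theorem to countable groups.

\begin{thm}[\cite{S19a}, {\cite[Thm.~1.2]{AS}}] \label{intro:as}
Let $G \acts X$ be an aperiodic Borel action and let $\cF$ be a countably generated $G$-invariant sub-$\sigma$-algebra. Suppose that $\nu \mapsto \pv^\nu$ is a Borel assignment of probability vectors with $\rh_G(X, \nu \given \cF) < \sH(\pv^\nu)$ for all $\nu \in \E_G(X)$. Then for each $\mu \in \M_G(X)$ there is a partition $\alpha$ such that $\salg_G(\alpha) \vee \cF = \Borel(X) \bmod \Null_\mu$ and $\dist_\nu(\alpha) = \pv^\nu$ for almost every ergodic component $\nu$ of $\mu$.
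\end{thm}

The measure $\mu$ plays no role in the hypothesis. Yet the partition depends on $\mu$, and the conclusion ignores both a set of ergodic measures and a set of points. Our main theorem removes $\mu$ altogether.

\begin{thm} \label{intro:main}
Let $G \acts X$ be an aperiodic Borel action of a countable group and let $\cF$ be a countably generated $G$-invariant sub-$\sigma$-algebra. Suppose that $\nu \mapsto \pv^\nu$ is a Borel assignment of probability vectors such that each $\nu \in \E_G(X)$ satisfies
\begin{equation} \label{eqn:hyp}
\rh_G(X, \nu \given \cF) < \sH(\pv^\nu) \quad \text{or} \quad \sH(\pv^\nu) = \infty.
\end{equation}
Then there is a Borel partition $\alpha$ such that
$$\salg_G(\alpha) \vee \cF = \Borel(X) \quad \text{and} \quad \dist_\nu(\alpha) = \pv^\nu \text{ for every } \nu \in \E_G(X).$$
If all $\pv^\nu$ are supported on $\{0, \ldots, k-1\}$, where $k \geq 2$, then $\alpha$ can be taken to have at most $k$ pieces.
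\end{thm}

The second alternative in (\ref{eqn:hyp}) admits measures of infinite Rokhlin entropy, which Theorem \ref{intro:as} excludes. Theorem \ref{intro:main} also has content when $\E_G(X)$ is empty. We prove that case first and use it in the general one.

\begin{thm} \label{intro:two}
A Borel action of a countable group with no invariant Borel probability measure has a Borel generator with two pieces.
\end{thm}

Whether such actions have finite generators was asked by Weiss for $\Z$ \cite{W89} and by Jackson, Kechris, and Louveau for all countable groups \cite{JKL02}. Tserunyan obtained a generator with $32$ pieces for continuous actions on $\sigma$-compact spaces \cite{T15}. Hochman proved Theorem \ref{intro:two} for $\Z$ \cite{H19}. Together with his uniform Krieger theorem \cite{H13}, this gave the case $G = \Z$ of Corollary \ref{intro:free} below. Chandgotia and Meyerovitch \cite{CM21} report that Hochman and Seward have extended the two-set generator theorem to all countable groups. We know of no written account of that work, and we claim no priority for the statement of Theorem \ref{intro:two}. The new statements here are those which allow invariant measures.

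We next describe what happens when the inequality in (\ref{eqn:hyp}) is not strict. Let $\sS$ be the $\sigma$-algebra generated by the map $x \mapsto \Stab_G(x)$. For finite $T \subseteq G$, let $X_T \in \sS$ be the set of $x$ for which the points $t \cdot x$, $t \in T$, are distinct. As in \cite[Sec.~3]{S20}, we say $\alpha$ is \emph{Bernoulli over $\cF$} for $\nu$ if, conditionally on $\cF \vee \sS$, the points of an orbit receive independent labels of law $\dist_\nu(\alpha)$. Precisely, for each finite $T$, the conditional law of $(\alpha(t \cdot x))_{t \in T}$ given $\cF \vee \sS$ must be $\dist_\nu(\alpha)^T$ almost everywhere on $X_T$.

\begin{thm} \label{intro:sharp}
Let $G \acts X$ be an aperiodic Borel action, let $\cF$ be a countably generated $G$-invariant sub-$\sigma$-algebra, and let $\nu \mapsto \pv^\nu$ be any Borel assignment of probability vectors. Call $\nu \in \E_G(X)$ \emph{critical} if $\rh_G(X, \nu \given \cF) = \sH(\pv^\nu) < \infty$. A partition as in Theorem \ref{intro:main} exists if and only if the following hold.
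\begin{enumerate}
\item[\rm (i)] $\rh_G(X, \nu \given \cF) \leq \sH(\pv^\nu)$ for every $\nu \in \E_G(X)$.
\item[\rm (ii)] No two critical measures have both the same vector and the same restriction to $\cF \vee \sS$.
\item[\rm (iii)] There is a Borel partition $\beta$ which, for every critical $\nu$, has distribution $\pv^\nu$, is Bernoulli over $\cF$, and satisfies $\salg_G(\beta) \vee \cF = \Borel(X) \bmod \Null_\nu$.
\end{enumerate}
\end{thm}

Finite orbits contribute only the obvious obstruction. Below, $u_k$ is the uniform vector of length $k$.

\begin{thm} \label{intro:shift}
Let $k \geq 2$. A Borel action $G \acts X$ embeds into $k^G$ if and only if
\begin{enumerate}
\item[\rm (a)] for each finite-index subgroup $\Lambda \leq G$, there are no more points with stabilizer $\Lambda$ in $X$ than in $k^G$, and
\item[\rm (b)] the union of the infinite orbits satisfies {\rm (i)--(iii)} above with $\cF$ trivial and $\pv^\nu = u_k$.
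\end{enumerate}
\end{thm}

For free actions the criterion is particularly simple.

\begin{cor} \label{intro:free}
Let $G$ be countably infinite and let $k \geq 2$. A free Borel action $G \acts X$ embeds into $k^G$ if and only if $\rh_G(X, \nu) < \log k$ for all $\nu \in \E_G(X)$, with at most one exception, which is isomorphic to the Bernoulli shift $(k^G, u_k^G)$.
\end{cor}

We also obtain, for all groups, the dichotomy proved for $\Z$ in \cite{T15,H19}.

\begin{cor} \label{intro:dich}
An aperiodic Borel action has either a finite Borel generator or an invariant probability measure of infinite Rokhlin entropy, but not both.
\end{cor}

Our last application concerns the free part $\Free(k^G)$ of the shift. Clause (ii) below relies on the recent counterexample to Gottschalk's surjunctivity conjecture \cite{OAI}; nothing else in the paper does.

\begin{cor} \label{intro:iso}
\begin{enumerate}
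\item[\rm (i)] Let $G$ be countably infinite and let $2 \leq k < l$. The actions on $\Free(k^G)$ and $\Free(l^G)$ are Borel isomorphic if and only if $\rh_G(k^G, u_k^G) < \log k$.
\item[\rm (ii)] There is a countably infinite group $G$ all of whose free Borel actions embed into $2^G$.
\end{enumerate}
\end{cor}

Two matters are left open. When the critical measures are countable in number, clause (iii) of Theorem \ref{intro:sharp} can be checked one measure at a time. We do not know if this remains so when there are uncountably many. Also, we do not treat the variant of Theorem \ref{intro:as} for outer Rokhlin entropy \cite[Thm.~4.3]{AS}.

The proof in \cite{AS} selects a generator for each ergodic measure by means of uniformization theorems which lose a null set. We avoid this by making only countable choices, and by recoding the result in a way that can be decoded without knowing the measure. This occupies Sections \ref{sec:code} and \ref{sec:gen}. The points seen by no invariant measure are handled in Section \ref{sec:comp}, and the remaining results are proved in Sections \ref{sec:crit} and \ref{sec:shift}.

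\section{Null sets and expressible maps} \label{sec:prelim}

Partitions are countable and Borel. Their pieces are labeled by elements of $\N = \{0, 1, \ldots\}$ and may be empty, and $\alpha(x)$ is the label of the piece containing $x$. The group acts on $L^G$ by $(g \cdot y)(t) = y(g^{-1} t)$. A partition $\alpha$ gives an equivariant map $\theta^\alpha : X \to \N^G$ by $\theta^\alpha(x)(g) = \alpha(g^{-1} \cdot x)$. Likewise the indicator of a set $A$ gives $\theta^A : X \to 2^G$. A countably generated invariant $\sigma$-algebra $\cF$ is generated by an equivariant Borel map $\pi_\cF : X \to (2^\N)^G$. By the Lusin--Souslin theorem \cite[Thm.~15.1]{K95}, $\salg_G(\alpha) \vee \cF = \Borel(X)$ if and only if $\theta^\alpha \times \pi_\cF$ is injective.

A Borel set is \emph{null} if it has measure zero for every $\nu \in \E_G(X)$, and $\Null$ is the ideal of these sets. The union of the translates of a null set is null. Unless a measure is named, ``almost every'' refers to $\Null$.

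When $\E_G(X) \neq \varnothing$, we fix an invariant Borel map $x \mapsto \nu_x \in \E_G(X)$ such that $X_\nu = \{x : \nu_x = \nu\}$ is $\nu$-conull for every $\nu \in \E_G(X)$ \cite{Far62,Var63}. We write $\sD$ for the $\sigma$-algebra it generates. We will often choose, for each $\nu$, the first object in a countable list which satisfies some Borel condition, and use that object on $X_\nu$. Such choices are Borel, and we usually suppress their dependence on $\nu$.

The first clause of the next lemma is essentially \cite[Lem.~3.6]{AS}.

\begin{lem} \label{lem:fibers}
Let $G \acts X$ be a Borel action with $\E_G(X) \neq \varnothing$, and let $f : X \to Y$ be an equivariant Borel map.
\begin{enumerate}
\item[\rm (i)] If $\Sigma \supseteq \sD$ is countably generated and $\Sigma = \Borel(X) \bmod \Null_\nu$ for every $\nu \in \E_G(X)$, then $\Sigma = \Borel(X) \bmod \Null$.
\item[\rm (ii)] If $f^{-1}(\Borel(Y)) = \Borel(X) \bmod \Null$, then $f$ is injective on a conull invariant Borel set.
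\item[\rm (iii)] The hypothesis of {\rm (ii)} holds if it holds modulo each $\Null_\nu$ and $\nu \mapsto f_*(\nu)$ is injective on $\E_G(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Let $\{C_j\}$ be a countable algebra generating $\Sigma$ and let $A$ be Borel. Let $B_n \in \Sigma$ agree on $X_\nu$ with the first $C_j$ such that $\nu(A \symd C_j) < 2^{-n}$. By the Borel--Cantelli lemma, $A = \liminf B_n \bmod \Null$.

(ii). Each member of a countable separating family differs from a set in $f^{-1}(\Borel(Y))$ by a null set. Discard the translates of these null sets.

(iii). For almost every $x$ the ergodic measure associated to $f(x)$ is $f_*(\nu_x)$. The Borel injection $f_*$ has a Borel left inverse, so $\sD \subseteq f^{-1}(\Borel(Y)) \bmod \Null$. Now apply (i) to $\sD \vee f^{-1}(\Borel(Y))$.
\end{proof}

Let $\Sigma$ be an invariant $\sigma$-algebra. Following \cite{S19a}, a map $\phi : A \to X$ is \emph{$\Sigma$-expressible} if $A$ has a partition into sets $Z_g \in \Sigma$, $g \in G$, with $\phi(x) = g \cdot x$ on $Z_g$. Images and preimages of sets in $\Sigma$ under such a map lie in $\Sigma$. Expressible maps are closed under composition. Expressible injections have expressible inverses and preserve all invariant measures.

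\begin{lem} \label{lem:match}
If $A, B$ are Borel and $\nu(A) \leq \nu(B)$ for all $\nu \in \E_G(X)$, then there is a $\salg_G(A, B)$-expressible injection into $B$ defined almost everywhere on $A$.
\end{lem}

\begin{proof}
We use the greedy matching of \cite[Sec.~3]{S19a}. Enumerate $G$ as $g_0, g_1, \ldots$. At stage $n$, match each unmatched $x \in A$ to $g_n \cdot x$ if the latter is an unmatched point of $B$. In the end no orbit meets both leftover sets, so for ergodic $\nu$ one of them is $\nu$-null. The leftover of $A$ has measure at most that of the leftover of $B$.
\end{proof}

Call $\Sigma$ \emph{rich} if it is countably generated, invariant, contains $\sD$, and every $\nu \in \E_G(X)$ is non-atomic on it. For an aperiodic action $\Borel(X)$ is rich.

\begin{lem} \label{lem:cut}
Let $\Sigma$ be rich, let $A \in \Sigma$, and let $\nu \mapsto (t_i^\nu)_{i \in \N}$ be Borel with $t_i^\nu \geq 0$ and $\sum_i t_i^\nu = \nu(A)$. Then $A$ has a partition into sets $A_i \in \Sigma$ with $\nu(A_i) = t_i^\nu$ for all $i$ and $\nu$.
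\end{lem}

\begin{proof}
Let $u : X \to [0,1]$ generate $\Sigma$. The function $x \mapsto \nu_x(\{z \in A : u(z) \leq u(x)\})$ is $\Sigma$-measurable and carries $\nu \res A$ to Lebesgue measure on $[0, \nu(A)]$. Take preimages of consecutive intervals of lengths $t_i^{\nu_x}$.
\end{proof}

Finally, recall that a Borel graph with degrees at most $n$ has a Borel maximal independent set and a Borel proper coloring with $n+1$ colors \cite[Props.~4.2 and 4.6]{KST99}.

\section{Actions without invariant measures} \label{sec:comp}

In this section we prove Theorem \ref{intro:two}. The outline is that of Hochman's proof for $\Z$ \cite{H19}. One separates the points whose statistics fail to be finitely additive from those which lose mass on a countable partition. This leads to a generator of bounded size, which is then reduced to two sets by inducing. Our coding steps are different, since no F{\o}lner sets are available. We use two known results.
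\begin{enumerate}
\item[(N)] If a countable Borel equivalence relation $E$ on $X$ has no invariant probability measure, then there are Borel injections $\psi_n : X \to X$, $n \in \N$, with disjoint ranges and with graphs contained in $E$. This is Nadkarni's theorem \cite{N90}; see \cite[Ch.~4]{BK96} and \cite[Sec.~2]{DJK94}.
\item[(T)] Every aperiodic Borel action admits an equivariant Borel map into the aperiodic part of $2^G$ \cite[Thm.~8.7]{T15}.
\end{enumerate}

Fix a symmetric probability measure $\lambda$ on $G$ with full support. For a Borel action $G \acts X$ and a Borel set $A$, define
$$d_x(A) = \sup_{z \in G \cdot x} \ \limsup_{n \to \infty} \ \frac{1}{n} \sum_{j < n} \lambda^{*j}(\{g \in G : g \cdot z \in A\}).$$
This is an invariant Borel function of $x$ which depends only on $\{g : g \cdot x \in A\}$. In particular $d_x(f^{-1}(A)) = d_{f(x)}(A)$ for equivariant $f$. It is monotone and finitely sub-additive in $A$. Let $\Phi$ be the operator $\Phi u(x) = \sum_g \lambda(g) u(g \cdot x)$. Since $\lambda(g) 1_{g \cdot A} \leq \Phi 1_A$, we have
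\begin{equation} \label{eqn:zero}
d_x(A) = 0 \ \Longrightarrow \ d_x(T \cdot A) = 0 \text{ for all finite } T \subseteq G.
\end{equation}
If $\mu$ is a non-zero ergodic invariant $\sigma$-finite measure and $\mu(A) < \infty$, then
\begin{equation} \label{eqn:erg}
d_x(A) = \mu(A) / \mu(X) \quad \text{for $\mu$-almost every } x.
\end{equation}
Indeed, the averages of $\Phi^j 1_A$ converge almost everywhere by the Hopf--Dunford--Schwartz theorem \cite[Sec.~1.7]{Kr85}. Their limit is the $L^2$-projection of $1_A$ to the $\Phi$-fixed vectors. These vectors are $G$-invariant because $2 \langle u - \Phi u, u \rangle = \sum_g \lambda(g) \|u - u \circ g\|^2$.

The coding in the next lemma is of the kind used by Tserunyan for $i$-compressible actions \cite{T15}.

\begin{lem} \label{lem:room}
Suppose $\M_G(Y) = \varnothing$, and let $R \subseteq Y$ be Borel with $d_y(R) > 0$ for all $y \in Y$.
\begin{enumerate}
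\item[\rm (i)] The restriction of the orbit relation to $R$ has no invariant probability measure.
\item[\rm (ii)] For every equivariant Borel map $f : X \to Y$ there is a Borel set $C \subseteq f^{-1}(R)$ with $\salg_G(C) \vee f^{-1}(\Borel(Y)) = \Borel(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Otherwise there is an ergodic such measure. It extends to an ergodic invariant $\sigma$-finite measure $\mu$ on $Y = G \cdot R$ with $\mu(R) = 1$ \cite[Sec.~3]{DJK94}. Since $\M_G(Y) = \varnothing$ we have $\mu(Y) = \infty$, and (\ref{eqn:erg}) contradicts our assumption on $R$.

(ii). By (i) and (N) there are Borel injections $\chi_{n,j} : R \to R$, $n, j \in \N$, which preserve orbits and have disjoint ranges. Enumerate $G$ as $g_0, g_1, \ldots$ and set $\psi_n(y) = \chi_{n,j}(g_j \cdot y)$, where $j$ is least with $g_j \cdot y \in R$. The maps $\psi_n : Y \to R$ are injections with disjoint ranges. Write $\psi_n(y) = c_n(y) \cdot y$ with $c_n : Y \to G$ Borel, and set $\phi_n(x) = c_n(f(x)) \cdot x$. As $f \circ \phi_n = \psi_n \circ f$, the maps $\phi_n : X \to f^{-1}(R)$ are also injections with disjoint ranges. They are $f^{-1}(\Borel(Y))$-expressible. Let $\{C_n\}$ generate $\Borel(X)$ and set $C = \bigcup_n \phi_n(C_n)$. Then $C_n = \phi_n^{-1}(C)$ for every $n$.
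\end{proof}

\begin{prop} \label{prop:four}
If $\M_G(X) = \varnothing$, then there are Borel sets $B_1, \ldots, B_4$ with $\salg_G(B_1, \ldots, B_4) = \Borel(X)$.
\end{prop}

\begin{proof}
Call an invariant Borel subset of $X$ \emph{tame} if it admits an equivariant Borel map into a null invariant Borel subset of $(2^G)^3$. Invariant Borel subsets of tame sets are tame, and hence so are countable unions of tame sets. It suffices to show that $X$ is tame. Indeed, Lemma \ref{lem:room}.(ii), with $R = Y$ the null set in question, then adds one set to the three which define the map.

For Borel $A, B \subseteq X$ consider the identities
\begin{equation} \label{eqn:rules}
\begin{gathered}
d_x(A \cup B) + d_x(A \cap B) = d_x(A) + d_x(B),\\
d_x(g \cdot A) = d_x(A) \ \ (g \in G), \qquad \sup_{T \text{ finite}} d_x(T \cdot A) = d_x(G \cdot A).
\end{gathered}
\end{equation}
The set where one of them fails is tame. To see this, write the same identities in $(2^G)^3$ for the sets $\{y : y_1(1_G) = 1\}$ and $\{y : y_2(1_G) = 1\}$. By (\ref{eqn:erg}) they fail only on a null invariant Borel set, and our set is its preimage under $\theta^A \times \theta^B \times \theta^B$.

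The action is aperiodic, so (T) gives a map $\pi$ into the aperiodic part of $2^G$. That space has pairwise disjoint Borel sets, infinitely many in number, each of which meets every orbit (this follows from the marker lemma \cite[Lem.~6.7]{KM04}). Let $R_1, R_2, \ldots$ be their preimages under $\pi$. Let $\psi_0, \psi_1$ be as in (N), and choose a partition $\{D_j : j \in \N\}$ of $X$ such that $\psi_i$ agrees on $D_j$ with a group element $g_{i,j}$. Let $\cA$ be the countable invariant algebra generated by the $R_n$ and the $D_j$.

After removing a tame set, we may assume that (\ref{eqn:rules}) holds for all $x$ and all $A, B \in \cA$. Thus each $d_x$ is an invariant finitely additive probability measure on $\cA$. The sets $g_{i,j} \cdot D_j$ are pairwise disjoint, so
$$\sum_j d_x(D_j) \leq 1/2.$$
For $n \geq 1$, let $T_n = T_n(x)$ be the first finite symmetric set with $d_x(T_n \cdot R_n) > 1 - 2^{-n-3}$. It is an invariant Borel function of $\pi(x)$. Choose invariant Borel functions $0 = k_0 < k_1 < \cdots$ of $x$ such that
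$$\sum_{j \geq k_n} d_x(D_j) < 2^{-n-3} |T_n|^{-2} \quad \text{for } n \geq 1.$$
For $n \geq 0$, let $F_n$ be the set which on each orbit equals the union of the $D_j$ with $k_n \leq j < k_{n+1}$. The sets $F_n$ cover $X$. Define, again orbit by orbit,
$$B = \bigcup_{n \geq 1} R_n \cap (T_n \cdot F_n), \qquad F_n' = T_n \cdot (B \cap R_n) \cup (X \setminus T_n \cdot R_n) \quad (n \geq 1),$$
and put $F_0' = F_0$. The $R_n$ are disjoint, so $B \cap R_n = R_n \cap (T_n \cdot F_n)$. It follows that
$$F_n \subseteq F_n' \subseteq T_n^2 \cdot F_n \cup (X \setminus T_n \cdot R_n) \quad (n \geq 1).$$
On any one orbit these sets agree with members of $\cA$. Hence $d_x(F_n') < 2^{-n-2}$ for $n \geq 1$, and $\sum_{n \geq 0} d_x(F_n') \leq 3/4$.

Set $f = \pi \times \theta^B \times \theta^{F_0}$. By construction $F_n' = f^{-1}(Y_n)$ for some Borel sets $Y_n \subseteq (2^G)^3$. So $f$ maps into the invariant Borel set
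$$\Big\{ y : G \cdot y \subseteq \textstyle\bigcup_n Y_n \text{ and } \sum_n d_y(Y_n) \leq 3/4 \Big\}.$$
This set is null, since by (\ref{eqn:erg}) an ergodic probability measure $\nu$ on it would satisfy $1 \leq \sum_n \nu(Y_n) \leq 3/4$.
\end{proof}

In passing from four sets to one, we must allow for non-trivial stabilizers. They also help: an equivariant injection preserves stabilizers, so parts of $X$ with different stabilizers can be coded separately.

\begin{proof}[Proof of Theorem \ref{intro:two}]
For a tuple $\tau = (h, a_1, \ldots, a_4) \in G^5$, put $a_0 = 1_G$ and
\begin{align*}
K &= \{a_i^{-1} h^j a_l : 0 \leq i, l \leq 4, \ |j| \leq 2\},\\
K_0 &= \{h, h^{-1}\} \cup \{a_i^{-1} h^j a_l : 0 \leq i \neq l \leq 4, \ |j| \leq 2\},\\
P_\tau &= \{x \in X : x \notin K_0 \cdot x\}.
\end{align*}
Since orbits are infinite, every point lies in some $P_\tau$. Partition $X$ into countably many invariant Borel sets according to the first $\tau$ for which $P_\tau$ meets $G \cdot x$, and according to whether $d_x(P_\tau) = 0$. The piece containing $x$ is determined by $\Stab_G(x)$. Embeddings of distinct pieces into $2^G$ therefore have disjoint images, and we may assume that $X$ is a single piece. Write $P = P_\tau$.

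Choose a Borel set $M \subseteq P$ which is maximal with the property that $M \cap K \cdot x = \{x\}$ for all $x \in M$. Then $P \subseteq K \cdot M$ and $M \cap K_0 \cdot M = \varnothing$. In particular $M$ meets every orbit, and by (\ref{eqn:zero}) we have $d_x(M) = 0$ if and only if $d_x(P) = 0$.

\emph{Case 1: $d_x(M) = 0$ for all $x$.} Let $O = \{y \in 2^G : y(1_G) = 1\}$, and let $Y$ be the set of $y \in G \cdot O$ with $d_y(O) = 0$. Then $\theta^M$ maps into $Y$, and $\M_G(Y) = \varnothing$ by (\ref{eqn:erg}). By (\ref{eqn:zero}), the set $R = Y \setminus K \cdot O$ has $d_y(R) = 1$ on $Y$. Lemma \ref{lem:room}.(ii) gives $C \subseteq X \setminus K \cdot M$ with $\salg_G(M, C) = \Borel(X)$. Set $A = M \cup C$. We claim
$$M = \{x \in A : A \cap K_0 \cdot x = \varnothing\}.$$
If $x \in M$, then $K_0 \cdot x$ misses both $M$ and $C$. Conversely, a point $x$ in the right side satisfies $x \notin K_0 \cdot x$. So $x \in A \cap P \subseteq A \cap K \cdot M = M$. Thus $M$ and $C$ belong to $\salg_G(A)$, and $\{A, X \setminus A\}$ is a Borel generator.

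\emph{Case 2: $d_x(M) > 0$ for all $x$.} We first find a countable group $\Gamma$ of $\salg_G(M)$-expressible permutations of $M$ whose orbits are the sets $M \cap G \cdot x$. Fix $g \in G$. For $x \in M$, let $I(x)$ be the maximal interval of integers containing $0$ such that $g^i \cdot x \in M$ for all $i \in I(x)$. Where $I(x) = \Z$, set $s_g(x) = t_g(x) = g \cdot x$. Otherwise the points $g^i \cdot x$, $i \in I(x)$, are distinct and form a path. Number its edges from the left end if there is one, and from the right end if not. Let $s_g$ exchange the endpoints of the even edges and let $t_g$ exchange those of the odd edges, fixing any remaining points. The maps $s_g, t_g$ generate a group $\Gamma$ as required.

By Lemma \ref{lem:room}.(i) the action $\Gamma \acts M$ has no invariant probability measure. Proposition \ref{prop:four}, applied to $\Gamma$, gives $B_1, \ldots, B_4 \subseteq M$ whose $\Gamma$-translates separate the points of $M$. Set
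$$A = M \cup \bigcup_{i=1}^4 (a_i \cdot B_i \cup h a_i \cdot B_i).$$
Each point of $A \setminus M$ lies in $h \cdot A \cup h^{-1} \cdot A$. No point of $M$ does, because $M \cap K_0 \cdot M = \varnothing$. Hence $M = A \setminus (h \cdot A \cup h^{-1} \cdot A)$. Next suppose $x \in M$, $1 \leq i \leq 4$, and $a_i \cdot x \in A$. Using $M \cap K_0 \cdot M = \varnothing$ again, we must have $a_i \cdot x = h^j a_i \cdot x'$ with $j \in \{0,1\}$ and $x' \in B_i$. Then $x \in M \cap K \cdot x' = \{x'\}$. Hence $B_i = M \cap a_i^{-1} \cdot A$. So $\salg_G(A)$ contains $M$ and all $\Gamma$-translates of the $B_i$. Since $M$ meets every orbit, $\theta^A$ is injective.
\end{proof}

From now on we may work modulo $\Null$, thanks to the following consequence.

\begin{cor} \label{cor:glue}
Let $G \acts X$ be a Borel action and let $\cF$ be a countably generated invariant sub-$\sigma$-algebra. Suppose that $\theta^\alpha \times \pi_\cF$ is injective on a conull invariant Borel set. Then there is a partition $\alpha' = \alpha \bmod \Null$ with $\salg_G(\alpha') \vee \cF = \Borel(X)$. Moreover, $\alpha'$ uses no label $i \geq 2$ whose piece in $\alpha$ is null.
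\end{cor}

\begin{proof}
Let $N$ be a null invariant Borel set which contains all null pieces of $\alpha$ and off which $\theta^\alpha \times \pi_\cF$ is injective. Let $G$ act on $N \times \N$ through the first coordinate. Theorem \ref{intro:two} gives an embedding $\iota : N \times \N \to 2^G \subseteq \N^G$, whose range is a null invariant Borel set. Define $s : \N^G \to \N^G$ by $s(\iota(z, n)) = \iota(z, n+1)$ on this range, and as the identity elsewhere. Then $s$ is an equivariant Borel injection whose range misses $\iota(N \times \{0\})$. Define $\alpha'$ by letting $\theta^{\alpha'}$ equal $s \circ \theta^\alpha$ off $N$ and $\iota(\cdot, 0)$ on $N$. Then $\theta^{\alpha'} \times \pi_\cF$ is injective. The labels have changed only on the null set $N \cup (\theta^\alpha)^{-1}(\iota(N \times \N))$, where the new labels are $0$ and $1$.
\end{proof}

\section{Coding for all measures at once} \label{sec:code}

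Throughout this section the action is aperiodic, $\E_G(X) \neq \varnothing$, and $\nu$ ranges over $\E_G(X)$. Statements about measurability and inclusions of $\sigma$-algebras are modulo $\Null$. Our goal is to encode a sequence of partitions, together with the map $x \mapsto \nu_x$, into one partition of prescribed distribution.

We begin by storing words of variable length, an idea which Seward used in \cite{S15}. A set of words is \emph{prefix-free} if none of them is a proper initial segment of another.

\begin{lem} \label{lem:words}
Let $\mathcal{W}$ be a prefix-free set of non-empty words over a finite alphabet $J$. Let $M, R \subseteq X$ and $w : M \to \mathcal{W}$ be Borel, with $\int_M |w| \, d\nu \leq \nu(R)$ for all $\nu$. Then there is a Borel map $c : R \to J$ such that $w$ is measurable with respect to $\Sigma = \salg_G(M, R, c)$.
\end{lem}

\begin{proof}
Set $M_i = \{x \in M : |w(x)| \geq i\}$ for $i \geq 1$, so that $\sum_i \nu(M_i) \leq \nu(R)$. Apply Lemma \ref{lem:match} successively to get injections $\phi_i$ from $M_i$ into $R \setminus \bigcup_{j < i} \phi_j(M_j)$. Let $c(\phi_i(x))$ be the $i$-th letter of $w(x)$, and extend $c$ to $R$ by a constant. We have $M_1 = M \in \Sigma$. If $M_1, \ldots, M_i \in \Sigma$, then $\phi_1, \ldots, \phi_i$ are $\Sigma$-expressible, so the first $i$ letters of $w$ are $\Sigma$-measurable. As $\mathcal{W}$ is prefix-free, these letters determine whether the word has ended. So $M_{i+1} \in \Sigma$, and the claim follows by induction.
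\end{proof}

Call a partition \emph{locally finite} if each $\nu$ gives positive measure to only finitely many of its pieces.

\begin{lem} \label{lem:store}
Let $\Sigma$ be rich, let $R \in \Sigma$, and let $\beta$ be locally finite. Let $\nu \mapsto \qv^\nu$ be a Borel assignment of probability vectors, and suppose $\nu(R) > 0$ and $\sH_\nu(\beta) < \nu(R) \sH(\qv^\nu)$ for all $\nu$. Then there is a partition $\gamma = \{C_i\}$ of $R$ with $\nu(C_i) = \nu(R) q_i^\nu$ for all $i, \nu$ and with $\beta \subseteq \salg_G(\gamma) \vee \Sigma$.
\end{lem}

\begin{proof}
Fix $\nu$. For $L \geq 1$ put $\ell_i = \lfloor L q_i \rfloor$ and $\ell = \sum_i \ell_i \leq L$. Let $J$ be the finite set of words of length $\ell$ in which each $i$ occurs exactly $\ell_i$ times. Counting only the arrangements of the letters $i < m$ and using Stirling's formula, we get
$$\liminf_{L \to \infty} \frac{\log |J|}{L} \geq - \sum_{i < m} q_i \log q_i + \Big( \sum_{i < m} q_i \Big) \log \Big( \sum_{i < m} q_i \Big).$$
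The right side tends to $\sH(\qv)$ as $m \to \infty$. So we can choose $L$ with $|J| \geq 2$, and then $N$, such that
\begin{equation} \label{eqn:rate}
\frac{\sH_\nu(\beta)}{\log |J|} + \frac{1}{N} < \frac{\nu(R)}{L}.
\end{equation}
There are countably many possibilities for $(L, J, N)$. Since $\sD \subseteq \Sigma$, we may treat them separately and assume that these data do not depend on $\nu$.

By Lemmas \ref{lem:cut} and \ref{lem:match}, divide $X$ into sets $M_1, \ldots, M_N \in \Sigma$ of equal measure and $R$ into sets $R_1, \ldots, R_L \in \Sigma$ of equal measure, with $\Sigma$-expressible bijections $\phi_j : M_1 \to M_j$ and $\psi_j : R_1 \to R_j$. For $x \in M_1$ set $b(x) = (\beta(\phi_j(x)))_{j \leq N}$. With respect to the normalized restriction of $\nu$ to $M_1$, the function $b$ takes finitely many values, and its entropy is at most
$$N \cdot \sH_\nu(\beta \given \{M_1, \ldots, M_N\}) \leq N \cdot \sH_\nu(\beta).$$
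By Kraft's inequality there is a prefix-free code over the alphabet $J$ which gives a value of probability $t$ a word of length $\lfloor - \log t / \log |J| \rfloor + 1$. There are countably many finite codes, so again we may assume that the code is independent of $\nu$. Let $w(x)$ be the codeword of $b(x)$. By (\ref{eqn:rate}) we have $\int_{M_1} |w| \, d\nu < \nu(R_1)$. Lemma \ref{lem:words} gives $c : R_1 \to J$ such that $b$, and hence $\beta$, is $\salg_G(c) \vee \Sigma$-measurable.

For $x \in R_1$, label the points $\psi_1(x), \ldots, \psi_\ell(x)$ by the letters of the word $c(x)$. The label $i$ is used on a set of measure $\nu(R) \ell_i / L \leq \nu(R) q_i$. Use Lemma \ref{lem:cut} on the rest of $R$ to obtain the exact distribution. The resulting $\gamma$ determines $c$ relative to $\Sigma$.
\end{proof}

It remains to encode a rich $\sigma$-algebra with no outside help. This must be done on a small set $Q$, in a way that survives whatever is later written outside $Q$. As in the classical proof of Krieger's theorem, we mark points by large blocks of $1$'s, and we insert $0$'s to prevent false markers. These $0$'s must then be located by the decoder. For this we use a code for memories with defective cells, in the spirit of Kuznetsov and Tsybakov \cite{KT74}.

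\begin{prop} \label{prop:header}
For every Borel function $\epsilon : \E_G(X) \to (0,1)$ there are a rich $\sigma$-algebra $\Sigma$ and Borel sets $C \subseteq Q$ such that $Q \in \Sigma$, $\nu(Q) < \epsilon(\nu)$ for all $\nu$, and $\Sigma \subseteq \salg_G(A)$ for every Borel set $A$ with $A \cap Q = C$.
\end{prop}

\begin{proof}
Let $\sH_2$ be the binary entropy function in base $2$. For each $\nu$ choose a rational $0 < \rho < 1/2$ such that $\eta = \sH_2(\rho) + 3 \rho$ satisfies $2 \eta + 10 \rho < \epsilon(\nu)$.

\emph{Step 1: markers.} Fix finite symmetric sets $1_G \in T_0 \subseteq T_1 \subseteq \cdots$ exhausting $G$, and write $\Int_j(A) = \{x : T_j \cdot x \subseteq A\}$. Fix a countable invariant algebra $\cA$ generating $\Borel(X)$. For each $\nu$ choose $S_0, U \in \cA$, integers $l \leq m$, and $g \in G$ such that
\begin{gather*}
0 < \nu(S_0) < \rho^2, \qquad \nu(T_l \cdot S_0) > 1 - \rho^2,\\
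g \cdot U \cap T_l \cdot U = \varnothing, \qquad g T_l \subseteq T_m, \qquad 0 < \nu(U) < \rho^2 |T_m|^{-3}.
\end{gather*}
We check that this is possible. The choice of $S_0$ and $l$ uses only that $\nu$ is non-atomic and ergodic. By aperiodicity there is $g$ such that $g \cdot x \notin T_l \cdot x$ on a set of positive measure. Each such $x$ lies in a set $U = g^{-1} \cdot V \setminus T_l \cdot V$ with $V \in \cA$. One of these sets has positive measure, and it satisfies $g \cdot U \cap T_l \cdot U = \varnothing$. Finally choose $m$ and shrink $U$.

Put $S = S_0 \cup (X \setminus T_l \cdot S_0)$. Then $T_l \cdot x$ meets $S$ for every $x$. We have $U \subseteq \Int_l(T_l \cdot U)$. On the other hand $\Int_m(T_l \cdot U) = \varnothing$, since for $t \in T_l$ and $u \in U$ the element $g t^{-1} \in T_m$ moves $t \cdot u$ out of $T_l \cdot U$. So there is a largest $n = n(\nu)$ with $\nu(\Int_n(T_l \cdot U)) > 0$, and $l \leq n < m$. Set
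$$M = \Int_n(T_l \cdot U), \qquad W = T_n \cdot M, \qquad D = S \cup T_m^2 \cdot W.$$
Then $M \subseteq W \subseteq T_l \cdot U$, $\Int_n(W) = M$, and $\Int_{n+1}(W)$ is null. Also $\nu(M) < \rho^2$ and $\nu(D) < 3 \rho^2$. We claim that
\begin{equation} \label{eqn:marker}
A \cap D = W \ \Longrightarrow \ M, W \in \salg_G(A).
\end{equation}
Suppose $A \cap D = W$, $l \leq j \leq m$, and $T_j \cdot x \subseteq A$. Then $T_l \cdot x$ meets $S \cap A \subseteq W$, so $T_j \cdot x \subseteq T_m^2 \cdot W \subseteq D$, and thus $T_j \cdot x \subseteq W$. Hence $\Int_j(A) = \Int_j(W)$. It follows that, for almost every $x$, the number $n(\nu_x)$ is the largest $j$ for which $G \cdot x$ meets $\Int_j(A)$. So $x \mapsto n(\nu_x)$ is $\salg_G(A)$-measurable, and (\ref{eqn:marker}) follows.

\emph{Step 2: locating $D$.} Enumerate $G$ as $g_0, g_1, \ldots$. For almost every $x$ there is a least $j(x)$ with $g_{j(x)} \cdot x \in M$. The \emph{cell} of $z \in M$ is
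$$V_z = \{x \in X \setminus W : g_{j(x)} \cdot x = z\}.$$
The function $j$ is injective on each cell and so orders it. The partial maps sending $z$ to the $i$-th point of $V_z$ are $\salg_G(M, W)$-expressible injections with disjoint ranges. Thus $\nu(B) = \int_M |B \cap V_z| \, d\nu(z)$ for Borel $B \subseteq X \setminus W$. After discarding a null invariant set, the cells are finite and partition $X \setminus W$.

Identify $V_z$ with $\{1, \ldots, N\}$, where $N = |V_z|$, and let $F_z \subseteq \{1, \ldots, N\}$ correspond to $D \cap V_z$. Call the cell \emph{good} if $N \geq 1 / \rho$ and $|F_z| \leq \rho N$, and \emph{bad} otherwise. The union of the bad cells has measure at most $\nu(M) / \rho + \nu(D) / \rho < 4 \rho$.

For integers $N, a \geq 1$ with $2a \leq N$, call $F \subseteq \{1, \ldots, N\}$ \emph{$(N,a)$-admissible} if
$$\sum_{i \leq |F|} \binom{N}{i} \leq 2^{a - |F|}.$$
List the admissible sets in order of non-decreasing size. The position of $F$ in this list is at most the left side above, while $\{a+1, \ldots, 2a\} \setminus F$ has at least $2^{a - |F|}$ subsets. So we can greedily define an injection $\kappa_{N,a}$ on the admissible sets with
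$$\kappa_{N,a}(F) \subseteq \{a+1, \ldots, 2a\} \setminus F.$$
These injections are fixed once and for all, and do not depend on $\nu$.

In a good cell let $a$ be the least integer which is at least $(\sH_2(\rho) + \rho) N$ and is not in $F_z$. Then $a \leq \eta N \leq N / 2$. Since $\sum_{i \leq \rho N} \binom{N}{i} \leq 2^{\sH_2(\rho) N}$, the set $F_z$ is $(N,a)$-admissible. Let $Q_0$ consist of $W$, all bad cells, and the positions $\{1, \ldots, 2a\} \cup F_z$ of each good cell. Let $C_0$ consist of $W$ and the positions $\{a\} \cup \kappa_{N,a}(F_z)$ of each good cell. Then
$$D \subseteq Q_0, \qquad C_0 \cap D = W, \qquad \nu(Q_0) < 2 \eta + 4 \rho + 3 \rho^2.$$

Suppose $A \cap Q_0 = C_0$. By (\ref{eqn:marker}), the sets $M$ and $W$, and therefore the ordered cells, are recovered from $A$. A cell is good exactly when it meets $A$. In that case $a$ is its first position in $A$, and $\kappa_{N,a}(F_z)$ is the set of positions in $\{a+1, \ldots, 2a\}$ which lie in $A$. This determines $F_z$. We conclude that $M, Q_0 \in \salg_G(A)$.

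\emph{Step 3: recording the measure.} Three applications of Lemma \ref{lem:match} give a set $R \in \salg_G(M, Q_0)$, disjoint from $Q_0$, with $\nu(R) = 3 \nu(M)$. By Lemma \ref{lem:cut}, partition $M$ into Borel sets $M_j$, $j \in \N$, with $\nu(M_j) = 2^{-j-1} \nu(M)$. Fix a Borel injection $\omega : \E_G(X) \to 2^\N$. For $z \in M_j$, let $w(z)$ be the word $1^j 0$ followed by the first $j$ digits of $\omega(\nu_z)$. All such words lie in one prefix-free set, and
$$\int_M |w| \, d\nu = \nu(M) \sum_j (2j+1) 2^{-j-1} = \nu(R).$$
Let $c : R \to \{0,1\}$ be given by Lemma \ref{lem:words}, and set
$$Q = Q_0 \cup R, \qquad C = C_0 \cup c^{-1}(1), \qquad \Sigma = \sD \vee \salg_G(Q, M_0, M_1, \ldots).$$
Then $\nu(Q) < 2 \eta + 10 \rho < \epsilon(\nu)$. The $\sigma$-algebra $\Sigma$ is rich, since an ergodic factor having sets of arbitrarily small positive measure is non-atomic. If $A \cap Q = C$, then $M$, $Q_0$, $R$, $c$, and hence $w$ are $\salg_G(A)$-measurable. Almost every orbit meets every $M_j$, so all digits of $\omega(\nu_x)$ are $\salg_G(A)$-measurable as well. Thus $\Sigma \subseteq \salg_G(A)$.
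\end{proof}

\begin{prop} \label{prop:recode}
Let $\beta_1, \beta_2, \ldots$ be locally finite partitions and let $\nu \mapsto \pv^\nu$ be a Borel assignment of probability vectors. Suppose that each $\nu$ satisfies $\sum_n \sH_\nu(\beta_n) < \sH(\pv^\nu)$ or $\sH(\pv^\nu) = \infty$. Then there is a partition $\alpha$ with $\dist_\nu(\alpha) = \pv^\nu$ for all $\nu$ such that $\salg_G(\alpha)$ contains $\sD$ and every $\beta_n$.
\end{prop}

\begin{proof}
Since $\sH(\pv^\nu) > 0$, we can let $a(\nu) < b(\nu)$ be the first two indices in the support of $\pv^\nu$. For $0 \leq s, t < \min(p_a, p_b)$, let $\qv_{s,t}$ be obtained from $\pv^\nu$ by subtracting $s$ from entry $a$, subtracting $t$ from entry $b$, and normalizing. If $\sH(\pv^\nu) = \infty$ then $\sH(\qv_{s,t}) = \infty$. Otherwise $(1 - s - t) \sH(\qv_{s,t})$ is continuous in $(s,t)$ and equals $\sH(\pv^\nu)$ at the origin. So there is a Borel choice of $0 < \epsilon(\nu) < \min(p_a, p_b)$ such that, when $\sH(\pv^\nu) < \infty$,
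$$\inf_{0 \leq s, t \leq \epsilon(\nu)} (1 - s - t) \sH(\qv_{s,t}) > \sum_n \sH_\nu(\beta_n).$$

Take $\Sigma, C, Q$ from Proposition \ref{prop:header}, and put $\qv^\nu = \qv_{\nu(C), \nu(Q \setminus C)}$. In both cases Lemma \ref{lem:cut} lets us partition $X \setminus Q$ into sets $R_n \in \Sigma$ with $\nu(R_n) > 0$ and $\sH_\nu(\beta_n) < \nu(R_n) \sH(\qv^\nu)$. Lemma \ref{lem:store} gives partitions $\gamma_n$ of $R_n$ with normalized distribution $\qv^\nu$ and with $\beta_n \subseteq \salg_G(\gamma_n) \vee \Sigma$. Let $\alpha$ equal $a(\nu_x)$ on $C$, $b(\nu_x)$ on $Q \setminus C$, and $\gamma_n$ on $R_n$. Then $\dist_\nu(\alpha) = \pv^\nu$.

On almost every orbit the least label which occurs is $a(\nu_x)$. So the set
$$A = \{x : \alpha(x) = \textstyle\min_g \alpha(g \cdot x)\} \in \salg_G(\alpha)$$
satisfies $A \cap Q = C \bmod \Null$. Hence $\sD \subseteq \Sigma \subseteq \salg_G(\alpha)$. In particular $\salg_G(\alpha)$ contains each $R_n$, hence each $\gamma_n$, and hence each $\beta_n$.
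\end{proof}

\section{Generating partitions for Borel actions} \label{sec:gen}

We now produce the partitions $\beta_n$ to which Proposition \ref{prop:recode} will be applied. Rather than select a generator for each $\nu$, we select an approximate generator from a countable list and then repeatedly correct it. The key fact is the following result of Alpeev and Seward \cite[Cor.~6.5.(i)]{AS}: for every countably generated invariant $\sigma$-algebra $\cF$, the function $\nu \mapsto \rh_G(X, \nu \given \cF)$ is Borel.

\begin{lem} \label{lem:select}
Assume the hypotheses of Theorem \ref{intro:main}, with $\E_G(X) \neq \varnothing$. Then there are locally finite partitions $\beta_1, \beta_2, \ldots$ such that $\sum_n \sH_\nu(\beta_n) < \sH(\pv^\nu)$ whenever $\sH(\pv^\nu) < \infty$, and
$$\cF \vee \sD \vee \salg_G(\beta_1, \beta_2, \ldots) = \Borel(X) \bmod \Null.$$
\end{lem}

\begin{proof}
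Fix an increasing sequence of finite partitions $\xi_n$ which together generate $\Borel(X)$, and let $\cP$ be the countable set of their coarsenings. If $\sH(\pv^\nu) = \infty$, put $\beta_n^\nu = \xi_n$.

For the remaining $\nu$, choose Borel functions $\epsilon_n(\nu) > 0$ with $\epsilon_1 > \rh_G(X, \nu \given \cF)$ and $\sum_n \epsilon_n < \sH(\pv^\nu)$. Set $\cF_0 = \cF$. Recursively let $\beta_n^\nu$ be the first member of $\cP$ such that, with $\cF_n = \cF_{n-1} \vee \salg_G(\beta_n^\nu)$,
\begin{equation} \label{eqn:select}
\sH_\nu(\beta_n^\nu) < \epsilon_n, \qquad \rh_G(X, \nu \given \cF_n) < \epsilon_{n+1}, \qquad \sH_\nu(\xi_n \given \cF_n) < 1/n.
\end{equation}
There are countably many possibilities for $\cF_n$, and for each of them these are Borel conditions on $\nu$.

We check that a suitable member of $\cP$ exists. By induction $\rh_G(X, \nu \given \cF_{n-1}) < \epsilon_n$. The ergodic case of Theorem \ref{intro:as} therefore gives a partition $\gamma$ with $\sH_\nu(\gamma) < \epsilon_n$ and $\salg_G(\gamma) \vee \cF_{n-1} = \Borel(X) \bmod \Null_\nu$. Pick a finite $T \subseteq G$ with $\sH_\nu(\xi_n \given \bigvee_{t \in T} t \cdot \gamma \vee \cF_{n-1}) < 1/(2n)$. For any $\delta > 0$ there is $\beta \in \cP$ with $\sH_\nu(\gamma \given \beta) + \sH_\nu(\beta \given \gamma) < \delta$. For this $\beta$, the three quantities in (\ref{eqn:select}) are at most $\sH_\nu(\gamma) + \delta$, $\delta$, and $1/(2n) + |T| \delta$, respectively. So (\ref{eqn:select}) holds if $\delta$ is small.

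Let $\beta_n$ agree with $\beta_n^\nu$ on $X_\nu$. By the last inequality in (\ref{eqn:select}), the $\sigma$-algebra in the statement equals $\Borel(X)$ modulo each $\Null_\nu$. Now apply Lemma \ref{lem:fibers}.(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
If $\E_G(X) = \varnothing$, this is Theorem \ref{intro:two}. Otherwise Lemma \ref{lem:select} and Proposition \ref{prop:recode} give a partition $\alpha$ with $\dist_\nu(\alpha) = \pv^\nu$ for all $\nu$ and with $\salg_G(\alpha) \vee \cF = \Borel(X) \bmod \Null$. By Lemma \ref{lem:fibers}.(ii), $\theta^\alpha \times \pi_\cF$ is injective on a conull invariant Borel set. Corollary \ref{cor:glue} modifies $\alpha$ on a null set so that $\salg_G(\alpha) \vee \cF = \Borel(X)$. Its last sentence gives the bound on the number of pieces.
\end{proof}

\section{Critical measures} \label{sec:crit}

For free ergodic actions, Seward proved that a generator which attains a finite Rokhlin entropy has independent translates \cite[Sec.~3]{S19b}. We adapt his argument to non-free actions. It requires a factor of small entropy which sees the stabilizers. Such factors are due to Seward and Tucker-Drob (see \cite{ST16} for free actions and \cite[Lem.~2.2]{S20} for the general statement). We include a proof of the case we need, using random colorings as in Ab\'ert and Weiss \cite{AW13}.

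\begin{lem} \label{lem:stab}
Let $G \acts X$ be aperiodic, let $\nu \in \E_G(X)$, and let $\epsilon > 0$. There are Borel sets $C_n$ with $\sum_n \sH_\nu(\{C_n, X \setminus C_n\}) < \epsilon$ such that $\Omega = \salg_G(C_1, C_2, \ldots)$ satisfies $\Stab_G(\pi_\Omega(x)) = \Stab_G(x)$ for $\nu$-almost every $x$.
\end{lem}

\begin{proof}
Fix $g \in G$ and $0 < \delta < 1/2$. We claim there is a set $C$ such that both $C$ and
$$Z(C) = \{x : g \cdot x \neq x \text{ and } \theta^C(g \cdot x) = \theta^C(x)\}$$
have measure less than $\delta$. Let $\xi_m$ be increasing finite partitions which separate points. Let $C$ be the random union of pieces of $\xi_m$ in which each piece is included independently with probability $u = \delta / 3$.

Suppose $g \cdot x \neq x$. In an infinite orbit, any finite set can be translated off any other finite set \cite{Ne76}. So for each $N$ there are $N$ disjoint pairs of the form $\{h \cdot x, h g \cdot x\}$. For large $m$ their points lie in distinct pieces of $\xi_m$, and then $x \in Z(C)$ with probability at most $(1 - 2u(1-u))^N$. Thus the expectation of $\nu(Z(C))$ tends to $0$ as $m \to \infty$. The expectation of $\nu(C)$ is $\delta / 3$, so Markov's inequality gives the claim.

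Now apply the claim to a sequence $(g_n, \delta_n)$ in which every element of $G$ occurs infinitely often and $\sum_n \sH(\delta_n, 1 - \delta_n) < \epsilon$.
\end{proof}

\begin{prop} \label{prop:rigid}
Let $G \acts X$ be aperiodic and let $\nu \in \E_G(X)$. If $\salg_G(\alpha) \vee \cF = \Borel(X) \bmod \Null_\nu$ and $\sH_\nu(\alpha) = \rh_G(X, \nu \given \cF) < \infty$, then $\alpha$ is Bernoulli over $\cF$ for $\nu$.
\end{prop}

\begin{proof}
We work modulo $\Null_\nu$. Fix a finite non-empty $T \subseteq G$. After a right translation we may assume $1_G \in T$. Put $\pv = \dist_\nu(\alpha)$ and $\alpha_T(x) = (\alpha(t \cdot x))_{t \in T}$. Fix $\epsilon > 0$, take $\Omega$ from Lemma \ref{lem:stab}, and set $\Sigma = \cF \vee \Omega$. Note that $\sS \subseteq \Omega$. By countable sub-additivity of Rokhlin entropy \cite[Cor.~4.6]{AS}, every partition $\beta$ with $\salg_G(\beta) \vee \Sigma = \Borel(X)$ satisfies
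\begin{equation} \label{eqn:subadd}
\sH(\alpha) = \rh_G(X, \nu \given \cF) \leq \epsilon + \sH(\beta \given \Sigma).
\end{equation}

Let $m_x$ and $m_x^T$ be the conditional laws of $\alpha$ and $\alpha_T$ given $\Sigma$. Since $\Sigma$ is invariant, the marginals of $m_x^T$ are the laws $m_{t \cdot x}$. So
$$\Delta(x) = \sum_{t \in T} \sH(m_{t \cdot x}) - \sH(m_x^T) \geq 0.$$
By coloring a graph of degree at most $|T|^2$ in the factor associated to $\Omega$, we can partition $X_T$ into $|T|^2 + 1$ sets $S \in \Omega$, each having pairwise disjoint translates $t \cdot S$, $t \in T$. For one such $S$, let $\beta$ equal $\alpha_T$ on $S$, a constant on $T \cdot S \setminus S$, and $\alpha$ elsewhere. Then $\alpha \subseteq \salg_G(\beta) \vee \Sigma$ and $\sH(\beta \given \Sigma) = \sH(\alpha \given \Sigma) - \int_S \Delta \, d\nu$. So (\ref{eqn:subadd}) gives
$$\sH(\alpha) - \sH(\alpha \given \Sigma) + \int_S \Delta \, d\nu \leq \epsilon.$$
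Write $\mathrm{D}(\cdot \| \cdot)$ for Kullback--Leibler divergence. We have
$$\mathrm{D}(m_x^T \| \pv^T) = \Delta(x) + \sum_{t \in T} \mathrm{D}(m_{t \cdot x} \| \pv), \qquad \int \mathrm{D}(m_x \| \pv) \, d\nu = \sH(\alpha) - \sH(\alpha \given \Sigma).$$
Therefore $\int_{X_T} \mathrm{D}(m_x^T \| \pv^T) \, d\nu \leq (|T|^2 + 1 + |T|) \epsilon$. Divergence is convex and $X_T \in \sS$, so the same bound holds for the conditional law of $\alpha_T$ given $\cF \vee \sS \subseteq \Sigma$. That law does not depend on $\epsilon$, so it equals $\pv^T$ on $X_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:sharp}]
Suppose the partition $\alpha$ exists. Clause (i) follows from the definition of Rokhlin entropy, and (iii) holds with $\beta = \alpha$ by Proposition \ref{prop:rigid}. The stabilizer of $x$ determines which of the points $t \cdot x$ coincide. So for critical $\nu$, the image of $\nu$ under $\theta^\alpha \times \pi_\cF$ is determined by $\pv^\nu$ and $\nu \res (\cF \vee \sS)$. As this map is injective, (ii) follows.

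Conversely assume (i)--(iii). By Theorem \ref{intro:two} we may assume $\E_G(X) \neq \varnothing$. The critical measures form a Borel set, so $X_0 = \{x : \nu_x \text{ is not critical}\}$ is an invariant Borel set. By (i), its ergodic measures satisfy (\ref{eqn:hyp}). Let $\alpha$ be given by Theorem \ref{intro:main} on $X_0$ and let it equal $\beta$ off $X_0$. Put $f = \theta^\alpha \times \pi_\cF$. For every $\nu \in \E_G(X)$ we have $\dist_\nu(\alpha) = \pv^\nu$, and $f$ is an isomorphism from $\nu$ to $f_*(\nu)$.

Suppose $f_*(\nu) = f_*(\nu')$. Then $\pv^\nu = \pv^{\nu'}$, and there is an isomorphism from $(X, \nu)$ to $(X, \nu')$ which preserves $\pi_\cF$. It necessarily preserves stabilizers. So $\nu$ and $\nu'$ agree on $\cF \vee \sS$ and have the same Rokhlin entropy relative to $\cF$. In particular both are critical or neither is. In the first case $\nu = \nu'$ by (ii), and in the second because $f$ is injective on $X_0$. By Lemma \ref{lem:fibers}, $f$ is injective on a conull invariant Borel set. Corollary \ref{cor:glue} finishes the proof.
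\end{proof}

\section{Embeddings into full shifts} \label{sec:shift}

We close by deriving the remaining results of the introduction.

\begin{proof}[Proof of Theorem \ref{intro:shift}]
Embeddings preserve stabilizers. So (a) is necessary, and the finite and infinite orbits may be treated separately.

Suppose first that $X$ is aperiodic. If (b) holds then Theorem \ref{intro:sharp} gives a Borel generator with $k$ pieces. Conversely, let $\alpha$ be such a generator. Then $\rh_G(X, \nu) \leq \sH_\nu(\alpha) \leq \log k$ for all $\nu \in \E_G(X)$, and $\rh_G(X, \nu) = \log k$ forces $\dist_\nu(\alpha) = u_k$. So (b) follows from Theorem \ref{intro:sharp} applied to the vectors $\dist_\nu(\alpha)$.

Now suppose that all orbits are finite and that (a) holds. Conjugacy classes of finite-index subgroups are finite, so we can choose a representative $\Lambda$ of each class in a Borel way. The points with stabilizer $\Lambda$ form finite subsets of $X$ and of $k^G$, on both of which $N_G(\Lambda) / \Lambda$ acts freely. By (a), the first set has no more $N_G(\Lambda)$-orbits than the second. Fix Borel linear orders on $X$ and $k^G$, and list these orbits according to their least points. Send the least point of the $i$-th orbit in $X$ to the least point of the $i$-th orbit in $k^G$, and extend equivariantly. This is well defined because stabilizers match. It is injective because points with stabilizer $\Lambda$ which share a $G$-orbit also share an $N_G(\Lambda)$-orbit. It is Borel by the Lusin--Novikov theorem \cite[Thm.~18.10]{K95}.
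\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:free}]
Here $\sS$ is trivial. So clause (ii) of Theorem \ref{intro:sharp} says that at most one ergodic measure has Rokhlin entropy $\log k$, and clause (iii) says that this measure is isomorphic to $(k^G, u_k^G)$. Since $\rh_G(k^G, u_k^G) \leq \log k$, the claim follows from Theorem \ref{intro:shift}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:dich}]
A Borel generator with $k$ pieces bounds all Rokhlin entropies by $\log k$. If the entropies of the ergodic measures are bounded, then Theorem \ref{intro:main} gives a finite Borel generator. If they are not, choose $\nu_n \in \E_G(X)$ with $\rh_G(X, \nu_n) \geq 2^n$. Then $\sum_{n \geq 1} 2^{-n} \nu_n$ has infinite Rokhlin entropy by \cite[Cor.~1.3]{AS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:iso}]
(i). Let $s$ be the supremum of the finite Rokhlin entropies of free ergodic probability-measure-preserving actions of $G$. Seward proved that $\rh_G(k^G, u_k^G) = \min(\log k, s)$ \cite[Thm.~1.10]{S19b}. Suppose this is less than $\log k$. Every ergodic measure on $\Free(l^G)$ has finite entropy, hence entropy at most $s < \log k$. By Corollary \ref{intro:free}, $\Free(l^G)$ embeds into $k^G$, necessarily into the free part. The reverse embedding is trivial, and the Schr\"oder--Bernstein construction gives an equivariant Borel isomorphism.

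If instead $\rh_G(k^G, u_k^G) = \log k$, then the uniform Bernoulli measures on two different $k$-element sub-alphabets are two ergodic measures on $\Free(l^G)$ of entropy $\log k$. By Corollary \ref{intro:free} there is no embedding into $k^G$.

(ii). Seward showed that Gottschalk's conjecture holds if every countably infinite group has a free ergodic probability-measure-preserving action of positive Rokhlin entropy \cite[Cor.~1.13]{S19b}. The conjecture is false \cite{OAI}. So for some countably infinite group all such actions have Rokhlin entropy zero. Apply Corollary \ref{intro:free} to this group with $k = 2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW13} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem{AS} A. Alpeev and B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups III}, Ergodic Theory Dynam. Systems 41 (2021). arXiv:1705.09707.

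\bibitem{BK96} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.

\bibitem{CM21} N. Chandgotia and T. Meyerovitch, \emph{Borel subsystems and ergodic universality for compact $\Z^d$-systems via specification and beyond}, Proc. Lond. Math. Soc. 123 (2021). arXiv:1903.05716.

\bibitem{DJK94} R. Dougherty, S. Jackson, and A. S. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994).

\bibitem{Far62} R. H. Farrell, \emph{Representation of invariant measures}, Illinois J. Math. 6 (1962).

\bibitem{H13} M. Hochman, \emph{Isomorphism and embedding of Borel systems on full sets}, Acta Appl. Math. 126 (2013).

\bibitem{H19} M. Hochman, \emph{Every Borel automorphism without finite invariant measures admits a two-set generator}, J. Eur. Math. Soc. 21 (2019), 271--317.

\bibitem{JKL02} S. Jackson, A. S. Kechris, and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002).

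\bibitem{K95} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KM04} A. S. Kechris and B. D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem{KST99} A. S. Kechris, S. Solecki, and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999).

\bibitem{Kr85} U. Krengel, \emph{Ergodic theorems}, de Gruyter, 1985.

\bibitem{KT74} A. V. Kuznetsov and B. S. Tsybakov, \emph{Coding in a memory with defective cells}, Problemy Peredachi Informatsii 10 (1974).

\bibitem{N90} M. G. Nadkarni, \emph{On the existence of a finite invariant measure}, Proc. Indian Acad. Sci. Math. Sci. 100 (1990).

\bibitem{Ne76} P. M. Neumann, \emph{The structure of finitary permutation groups}, Arch. Math. 27 (1976).

\bibitem{OAI} OpenAI, \emph{A counterexample to Kaplansky's direct-finiteness conjecture in characteristic two}, preprint, September 2026, github.com/openai/math.

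\bibitem{S15} B. Seward, \emph{Ergodic actions of countable groups and finite generating partitions}, Groups Geom. Dyn. 9 (2015).

\bibitem{S19a} B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups I}, Invent. Math. 215 (2019). arXiv:1405.3604.

\bibitem{S19b} B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups II}, J. Mod. Dyn. 15 (2019). arXiv:1501.03367.

\bibitem{S20} B. Seward, \emph{Positive entropy actions of countable groups factor onto Bernoulli shifts}, J. Amer. Math. Soc. 33 (2020). arXiv:1804.05269.

\bibitem{ST16} B. Seward and R. D. Tucker-Drob, \emph{Borel structurability on the $2$-shift of a countable group}, Ann. Pure Appl. Logic 167 (2016).

\bibitem{T15} A. Tserunyan, \emph{Finite generators for countable group actions in the Borel and Baire category settings}, Adv. Math. 269 (2015). arXiv:1204.0829.

\bibitem{Var63} V. S. Varadarajan, \emph{Groups of automorphisms of Borel spaces}, Trans. Amer. Math. Soc. 109 (1963).

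\bibitem{W89} B. Weiss, \emph{Countable generators in dynamics---universal minimal models}, Contemp. Math. 94 (1989).

\end{thebibliography}

\end{document}
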